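\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{definition}
\newtheorem{assumption}{\sc Assumption}
\newtheorem{example}{\sc Example}
\newtheorem*{note}{\sc Note}
\newtheorem*{remark}{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\law}{\operatorname{law}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Moments of Vector Valued Polynomials\\ in Non-Gaussian Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all moments of a multilinear form in independent log-concave
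random vectors, with values in any Banach space, up to constants depending only
on the order. This proves in every order the conjecture of Adamczak and Lata\l a
on chaos with log-concave tails, including Rademacher chaos, and the conjecture
of Adamczak, Lata\l a and Meller on Gaussian chaos in Banach spaces. Appell
expansions extend the result to arbitrary polynomials in independent symmetric
log-concave variables.
\end{abstract}

\tableofcontents

\section{Background and Introduction}

The moments of a linear form in independent symmetric variables with log-concave
tails are known up to universal factors \cite{GK95,La96}. Lata\l a obtained such
estimates for chaos of order two \cite{La99} and for Gaussian chaos of any order
\cite{La06}. Arbitrary Gaussian polynomials are treated in \cite{AW15}, and upper
bounds under other tail conditions can be found in \cite{GSS21}. Adamczak and
Lata\l a \cite{AL12} proposed a formula for chaos of any order $d$ with
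log-concave tails. They proved the lower bound in general, and the upper bound
for $d\le3$ and for exponential variables. As far as we know, the case $d\ge4$
has remained open even for random signs.

\medskip
For coefficients in a Banach space, the classical Gaussian estimates
\cite{Bo84,AG93} involve expected suprema which are hard to evaluate. Adamczak,
Lata\l a and Meller \cite{ALM20,ALM21} conjectured a formula in which the suprema
over deterministic vectors stand outside the expectations. They proved it up to
additional terms, which can be removed in special spaces such as $L^q$.

\medskip
For dependent coordinates the linear case was settled only recently. Zhang
\cite{Zh26} proved Lata\l a's conjecture that the $p$-th moment of a norm of a
log-concave vector is controlled by its mean and by the $p$-th moments of linear
functionals.

\bigskip
\noindent{\it Aim of this work.} We prove one estimate which contains all three
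statements. We state it in the notation of
Kondratiev, Streit, Westerkamp and Yan \cite{KSWY98}, using the
differential operators $D(\Phi)$ with constant coefficients which generate the
dual Appell system. For a $d$-linear map $A$ we show that
\[
 \big(\E\|A(X)\|^p\big)^{1/p}\ \simeq\
 \max_{J\subset\{1,\dots,d\}}\ \sup_{\Phi\in Z_p^J}\ \E\,\|D(\Phi)A(X)\| ,
\]
where $Z_p^J$ consists of the dual Appell kernels of the unit ball of $L^{p'}$.

\bigskip
\noindent{\it Central results.} With constants depending only on the degree,
\begin{itemize}
\item the above estimate holds for any independent centered log-concave vectors
$X^{(1)},\dots,X^{(d)}$ and any Banach space (Theorem \ref{main});
\item for independent symmetric coordinates with log-concave tails the sets
$Z_p^J$ are computed explicitly, which proves the conjecture of \cite{AL12} and
its vector valued extension (Theorem \ref{explicit});
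\item the Gaussian case is the conjecture of \cite{ALM20,ALM21}
(Example \ref{gauss});
\item two-sided estimates hold for arbitrary vector valued polynomials in
independent symmetric log-concave variables (Theorem \ref{poly}).
\end{itemize}

\noindent
Our main tool is Zhang's comparison of information budgets
\cite[Proposition 2.2]{Zh26}, which we reprove with a side variable. The new
point is that this comparison preserves two marginal laws. It can therefore be
applied to one variable after another without losing the entropy bounds already
obtained.

\section{Preliminaries}

Throughout, $F$ is a real Banach space and $[d]=\{1,\dots,d\}$. All maps into $F$
that we consider have finite dimensional range. For an $F$-valued random variable
$W$ we write $\|W\|_p=(\E\|W\|^p)^{1/p}$. The notation $a\lesssim b$ means
$a\le Cb$ with $C$ depending only on $d$, and $a\simeq b$ means
$a\lesssim b\lesssim a$. No attempt is made to optimize the dependence on $d$.

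\subsection{Some facts on relative entropy}

Let $H(P|Q)$ denote relative entropy and $I(V;Y|U)$ conditional mutual
information. For a reference measure $\mu$ put
\[
 H_\mu(Y|U)=\E\,H\big(\law(Y|U)\,\big|\,\mu\big).
\]
We need the following standard facts, see e.g.\ \cite{PW25}. First,
\begin{equation}\label{chain1}
 H_\mu(Y|U,V)=H_\mu(Y|U)+I(V;Y|U).
\end{equation}
In particular $H_\mu(Y|\cdot)$ increases when we condition on more. Second,
\begin{multline}\label{chain2}
 H\big(\law(L,Y^{(1)},\dots,Y^{(d)})\,\big|\,
        \law(L)\otimes\mu_1\otimes\dots\otimes\mu_d\big)\\
 =\sum_{j=1}^d H_{\mu_j}\big(Y^{(j)}\,\big|\,L,Y^{(1)},\dots,Y^{(j-1)}\big).
\end{multline}
Third, every event $\mathcal E$ satisfies
\begin{equation}\label{event}
 P(\mathcal E)\log\frac1{Q(\mathcal E)}\le H(P|Q)+1 .
\end{equation}
Finally, if $V$ and $Y$ are independent given $(U,Z)$, then
$I(V;Y|U)\le I(V;Z|U)$. This is the data processing inequality.

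\subsection{Log-concave measures}

Log-concavity will enter through the following theorem of McCann, see
\cite[Theorem 9.4.10]{AGS08}.

\begin{theorem}\label{mccann}
Let $\mu$ be a log-concave probability measure with a density on $\R^n$. Let
$P_0,P_1$ have finite second moments and finite entropy relative to $\mu$, and
let $(Y_0,Y_1)$ be their optimal coupling for the quadratic cost. Then for
$0\le t\le1$
\[
 H\big(\law((1-t)Y_0+tY_1)\,\big|\,\mu\big)\le(1-t)H(P_0|\mu)+tH(P_1|\mu).
\]
\end{theorem}

\noindent
The optimal coupling can be chosen as a measurable function of $(P_0,P_1)$
\cite[Corollary 5.22]{Vi09}. Hence the theorem applies to conditional laws.

\begin{assumption}\label{A1}
The random vectors $X^{(j)}$, $j\in[d]$, are independent. Each has a centered
log-concave law $\mu_j$ on a Euclidean space $E_j$.
\end{assumption}

\noindent
Passing to the span of the support, we may suppose that $\mu_j$ has a density.
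We put $X=(X^{(1)},\dots,X^{(d)})$ and $\mu=\mu_1\otimes\dots\otimes\mu_d$, and we
let $A:E_1\times\dots\times E_d\to F$ be a $d$-linear map.

\begin{lemma}\label{growth}
There is a universal $C$ such that $\|A(X)\|_q\le(Cq/p)^d\|A(X)\|_p$ for
$q\ge p\ge1$.
\end{lemma}

\begin{proof}
For $d=1$ this is Borell's inequality for seminorms
\cite[Theorem 2.4.6]{BGVV14}. In general we apply it in the first variable, and
then apply the induction hypothesis to $A$ viewed as a $(d-1)$-linear map into
$L^p(\mu_1;F)$.
\end{proof}

\section{The Appell system and its kernels}

We recall the construction of \cite{KSWY98} in finite dimension. Let $X$ be any
random vector whose Laplace transform is finite near zero. Its Appell polynomials
are defined by
\[
 \frac{e^{\langle\theta,x\rangle}}{\E e^{\langle\theta,X\rangle}}
 =\sum_{k\ge0}\frac1{k!}\langle P_k(x),\theta^{\otimes k}\rangle .
\]
For a tensor $\Phi$ of order $k$ let
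$D(\Phi)\varphi=\langle\Phi,\nabla^k\varphi\rangle$. The dual system consists of
the functionals $Q_k(\Phi)=D(\Phi)^*1$, that is,
$\varphi\mapsto\E\,D(\Phi)\varphi(X)$. The two systems are biorthogonal. Thus
every polynomial has the expansion
\begin{equation}\label{Pexp}
 \varphi=\sum_k\frac1{k!}\big\langle P_k,\E\nabla^k\varphi(X)\big\rangle ,
\end{equation}
and every $g\in L^r$, $r>1$, acts on polynomials by
\begin{equation}\label{Qexp}
 \E\,g\,\varphi(X)=\sum_k\E\,D(\Phi^{(k)})\varphi(X),
 \qquad \Phi^{(k)}=\frac1{k!}\E\,g\,P_k(X).
\end{equation}

\begin{note}
Formula (\ref{Pexp}) is an algebraic identity: both sides have the same expected
derivatives of all orders. It needs neither smoothness nor non-degeneracy of the
measure, and it holds for $F$-valued $\varphi$.
\end{note}

We return to Assumption \ref{A1}. Since the generating function factorizes, the
component of the Appell system which is linear in each variable $j\in J$, and
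constant in the others, is
\[
 X^J=\bigotimes_{j\in J}X^{(j)}\in E_J=\bigotimes_{j\in J}E_j .
\]
For $\Phi\in E_J$ the polynomial $D(\Phi)A$ is obtained by inserting $\Phi$ into
the arguments $j\in J$ of $A$. It is multilinear in the remaining ones.

\begin{definition}
For $J\subset[d]$, $1\le p<\infty$ and $1/p+1/p'=1$ let
\[
 Z_p^J=\big\{\E\,gX^J\ \big|\ \|g\|_{p'}\le1\big\},\qquad
 \tn{A}_p=\max_{J\subset[d]}\ \sup_{\Phi\in Z_p^J}\E\,\|D(\Phi)A(X)\| .
\]
\end{definition}

\noindent
Here $Z_p^\emptyset=[-1,1]$, so the term $J=\emptyset$ is $\E\|A(X)\|$. By
conditioning, we may always take $g$ to be a function of $(X^{(j)})_{j\in J}$.

\begin{lemma}\label{bodies}
The sets $Z_p^J$ are symmetric, convex and compact. Moreover
\begin{enumerate}
\item[(a)] $\sup_{\Phi\in Z_p^J}\langle T,\Phi\rangle=\|\langle T,X^J\rangle\|_p$
for all $T\in E_J$;
\item[(b)] if $\Phi\in Z_p^I$, $\Psi\in Z_p^J$ and $I\cap J=\emptyset$, then
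$\Phi\otimes\Psi\in Z_p^{I\cup J}$;
\item[(c)] the term $J=[d]$ of $\tn{A}_p$ is the weak moment
\[
 w_p(A)=\sup\big\{\|f(A(X))\|_p\ \big|\ f\in F^*,\ \|f\|\le1\big\};
\]
\item[(d)] $\tn{A}_p\le\|A(X)\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence and (a) follow from the duality of $L^p$ and $L^{p'}$. For (b)
multiply the two functions $g$, which are independent. Statement (c) is (a)
applied to $T=f\circ A$. For (d) let $\Phi=\E gX^J$. Then $D(\Phi)A(X)$ is the
expectation of $gA(X)$ over the variables in $J$, and H\"older's inequality
applies.
\end{proof}

\section{Change of measure}

To reverse (d) we must estimate $\E\|A(Y)\|$ when the law of $Y$ has a bounded
density with respect to $\mu$. The norm is attained by a functional $L$ which
depends on $Y$. We will replace $L$ by one which depends on $Y$ only weakly.

We begin with a single variable. Apart from the presence of $U$, the next
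proposition and its proof are due to Zhang \cite{Zh26}.

\begin{proposition}\label{one}
Let $\nu$ be a centered log-concave measure with a density on $\R^n$, and let
$h,\eps>0$. Let $L$ take finitely many values, and let $U$ and $Y\in\R^n$ be
random vectors with $\E|Y|^2<\infty$ and $H_\nu(Y|U)\le h$. Let $a(l,U)\in\R^n$ be
square integrable for every value $l$ of $L$. Then there is a triple $(L',U',Y')$
such that
\[
 \law(L',U')=\law(L,U),\quad \law(U',Y')=\law(U,Y),\quad H_\nu(Y'|L',U')\le2h
\]
and
\[
 \E\langle a(L,U),Y\rangle\le\E\langle a(L',U'),Y'\rangle
 +2\,\E\max_l\langle a(l,U),G\rangle+\eps ,
\]
where $G$ has law $\nu$ and is independent of $U$.
\end{proposition}

\begin{proof}
For integers $k\ge0$ we consider two classes of joint laws. In both, the pair
$(L,U)$ has its given law.
\begin{itemize}
\item $\mathcal Y_k$ consists of the laws of $(L,U,Y)$ in which $(U,Y)$ has its
given law and $I(L;Y|U)\le kh$.
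\item $\mathcal G_k$ consists of the laws of $(L,U,G)$ in which $G$ has law $\nu$,
is independent of $U$, and $I(L;G|U)\le kh$.
\end{itemize}
The classes contain the conditionally independent couplings. Let $R_k$ and $S_k$
be the suprema of $\E\langle a(L,U),Y\rangle$ over $\mathcal Y_k$ and of
$\E\langle a(L,U),G\rangle$ over $\mathcal G_k$. They are finite by the
Cauchy--Schwarz inequality. We claim that
\begin{equation}\label{step}
 R_{k+2}-R_{k+1}\le2\,(S_{k+1}-S_k).
\end{equation}

Take a law in $\mathcal G_k$ and a law in $\mathcal Y_{k+2}$. By (\ref{chain1}),
\[
 H_\nu(G|L,U)\le kh,\qquad H_\nu(Y|L,U)\le(k+3)h .
\]
The conditional laws of $G$ and $Y$ given $(L,U)$ therefore almost surely have
finite entropy, and they almost surely have finite second moments. Couple them
optimally and put $Z=\frac23G+\frac13Y$. By (\ref{chain1}) and
Theorem \ref{mccann},
\[
 I(L;Z|U)\le H_\nu(Z|L,U)\le\tfrac23kh+\tfrac13(k+3)h=(k+1)h .
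\]
Now draw $\tilde L$ from the conditional law of $L$ given $(U,Z)$, independently
of everything else given $(U,Z)$. Then $(\tilde L,U,Z)$ has the law of $(L,U,Z)$.
By data processing, $I(\tilde L;G|U)$ and $I(\tilde L;Y|U)$ are at most $(k+1)h$.
So the law of $(\tilde L,U,G)$ lies in $\mathcal G_{k+1}$ and that of
$(\tilde L,U,Y)$ lies in $\mathcal Y_{k+1}$. Hence
\begin{align*}
 \tfrac23\E\langle a(L,U),G\rangle+\tfrac13\E\langle a(L,U),Y\rangle
 &=\E\langle a(L,U),Z\rangle=\E\langle a(\tilde L,U),Z\rangle\\
 &\le\tfrac23S_{k+1}+\tfrac13R_{k+1}.
\end{align*}
Taking suprema gives (\ref{step}).

Since $L$ takes finitely many values, the original triple belongs to
$\mathcal Y_{m+1}$ for some $m\ge1$. Summing (\ref{step}) over $0\le k<m$ gives
\[
 \E\langle a(L,U),Y\rangle\le R_{m+1}\le R_1+2(S_m-S_0).
\]
In $\mathcal G_0$ the centered vector $G$ is independent of $(L,U)$, so $S_0=0$.
Clearly $S_m\le\E\max_l\langle a(l,U),G\rangle$. It remains to choose a law in
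$\mathcal Y_1$ which attains $R_1$ up to $\eps$. It has the required entropy
bound by (\ref{chain1}).
\end{proof}

Now we treat all variables. For $Y=(Y^{(1)},\dots,Y^{(d)})$ independent of $X$,
let $Y[j]$ be the tuple obtained by replacing $Y^{(j)}$ with $X^{(j)}$.

\begin{theorem}\label{change}
Let Assumption \ref{A1} hold and let $h,\eps>0$. Let $\sigma\le e^h\mu$ be a
probability measure and $\mathcal L$ a finite subset of the unit ball of $F^*$.
Then there is a pair $(L,Y)$ with $L\in\mathcal L$ and $\law(Y)=\sigma$ such that
\begin{equation}\label{total}
 H\big(\law(L,Y)\,\big|\,\law(L)\otimes\mu\big)\le2dh
\end{equation}
and
\[
 \E\max_{f\in\mathcal L}f(A(Y))\le\E\,L(A(Y))+2\sum_{j=1}^d\E\|A(Y[j])\|+\eps .
\]
\end{theorem}

\begin{proof}
We start with $Y$ of law $\sigma$ and with $L$ a maximizer of $f(A(Y))$. We change
the joint law in $d$ steps, and the law of $Y$ will remain $\sigma$ throughout.

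In step $j$ we apply Proposition \ref{one}, with $\eps/d$, to $\nu=\mu_j$, the
vector $Y^{(j)}$ and $U=(Y^{(i)})_{i\ne j}$. The vector $a(f,U)$ represents the
linear functional
\[
 y\mapsto f\big(A(Y^{(1)},\dots,Y^{(j-1)},y,Y^{(j+1)},\dots,Y^{(d)})\big).
\]
The integrability conditions hold because $\sigma\le e^h\mu$ has all moments. By
(\ref{chain2}), with a constant label and with $j$ ordered last,
$H_{\mu_j}(Y^{(j)}|U)\le H(\sigma|\mu)\le h$. The step preserves the law of $Y$
and the law of $(L,U)$. It lowers $\E\,L(A(Y))$ by at most
$2\E\|A(Y[j])\|+\eps/d$, a quantity which depends only on $\sigma$. This gives the
second assertion.

Immediately after step $j$ we have, by (\ref{chain1}),
\begin{equation}\label{kept}
 H_{\mu_j}\big(Y^{(j)}\,\big|\,L,Y^{(1)},\dots,Y^{(j-1)}\big)
 \le H_{\mu_j}\big(Y^{(j)}\,\big|\,L,U\big)\le2h .
\end{equation}
The left side depends only on the law of $(L,Y^{(1)},\dots,Y^{(j)})$. A later step
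$k>j$ preserves the law of $(L,(Y^{(i)})_{i\ne k})$, so it does not change that
side. After step $d$ the left side of (\ref{kept}) is thus at most $2h$ for every
$j$, and (\ref{chain2}) gives (\ref{total}).
\end{proof}

\section{The characterization theorem}

Let $\E_j$ denote expectation in $X^{(j)}$ alone. The following proposition lowers
the order by one.

\begin{proposition}\label{lower}
Under Assumption \ref{A1}, for all $p\ge1$,
\[
 \|A(X)\|_p\lesssim w_p(A)+\sum_{j=1}^dM_j,\qquad
 M_j=\big\|\,\E_j\|A(X)\|\,\big\|_p .
\]
\end{proposition}

\begin{proof}
We may suppose that $M=\|A(X)\|_p>0$, and then $w_p(A)>0$. By
Lemma \ref{growth}, $\|A(X)\|_{2p}\le KM$ with $K=K(d)\ge1$. The Paley--Zygmund
inequality, applied to $\|A(X)\|^p$, shows that the set $\Omega=\{\|A\|\ge M/2\}$
satisfies
\begin{equation}\label{PZ}
 \mu(\Omega)\ge(1-2^{-p})^2K^{-2p}\ge e^{-\kappa p},\qquad \kappa=2\log(2K).
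\end{equation}
Let $\sigma=\mu(\,\cdot\,|\Omega)$, so that $\sigma\le e^{\kappa p}\mu$. By
H\"older's inequality, $\int W\,d\sigma\le e^\kappa\|W\|_{L^p(\mu)}$ for every
$W\ge0$. For $Y$ of law $\sigma$ this gives
\begin{equation}\label{holder}
 \E\|A(Y[j])\|\le e^\kappa M_j,\qquad \E\|A(Y)\|^2\le e^\kappa K^2M^2 .
\end{equation}

Choose a finite subset $\mathcal L$ of the unit ball of $F^*$ with
$\max_{f\in\mathcal L}f(v)\ge\|v\|/2$ on the span of the range of $A$.
Theorem \ref{change}, with $h=\kappa p$, yields a pair $(L,Y)$ for which
\begin{equation}\label{quarter}
 M/4\le\E\,L(A(Y))+2e^\kappa\sum_jM_j+\eps .
\end{equation}
For $t>1$ let $\mathcal E$ be the event $L(A(Y))>t\,w_p(A)$. Under
$\law(L)\otimes\mu$ it has probability at most $t^{-p}$, by Markov's inequality.
So (\ref{event}) and (\ref{total}) give
$\Prob(\mathcal E)\le(2d\kappa+1)/\log t$. By (\ref{holder}) and the
Cauchy--Schwarz inequality,
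\[
 \E\,L(A(Y))\le t\,w_p(A)+\Big(\frac{2d\kappa+1}{\log t}\Big)^{1/2}e^{\kappa/2}KM .
\]
Fix $t=t(d)$ so large that the last term is at most $M/8$. Inserting this into
(\ref{quarter}) and letting $\eps\to0$ proves the proposition.
\end{proof}

\begin{theorem}\label{main}
Under Assumption \ref{A1}, for every Banach space $F$, every $d$-linear map $A$
into $F$ and every $p\ge1$,
\[
 \tn{A}_p\le\|A(X)\|_p\lesssim\tn{A}_p .
\]
\end{theorem}

\begin{proof}
The first inequality is Lemma \ref{bodies}(d). We prove the second by induction on
$d$, for all Banach spaces at once. For $d=0$ the map is constant and there is
nothing to show.

By Lemma \ref{bodies}(c), $w_p(A)\le\tn{A}_p$. The number $M_j$ is the $p$-th
moment of $A$ viewed as a $(d-1)$-linear map into $L^1(\mu_j;F)$. The induction
hypothesis and Fubini's theorem give
\[
 M_j\lesssim\max_{J\subset[d]\setminus\{j\}}\ \sup_{\Phi\in Z_p^J}
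 \E\|D(\Phi)A(X)\|\le\tn{A}_p .
\]
Proposition \ref{lower} completes the induction.
\end{proof}

Markov's inequality and (\ref{PZ}) turn this into two-sided tail estimates.

\begin{corollary}\label{tails}
There is $C=C(d)$ such that for all $p\ge1$
\[
 \Prob\big(\|A(X)\|>C\tn{A}_p\big)\le e^{-p},\qquad
 \Prob\big(\|A(X)\|\ge\tfrac12\tn{A}_p\big)\ge e^{-Cp}.
\]
\end{corollary}

\begin{example}
For $d=1$ we recover Zhang's comparison of weak and strong moments, without his
sharp coefficient of the mean. For $d=2$, with $X'=X^{(1)}$ and $X''=X^{(2)}$,
\begin{multline*}
 \|A(X',X'')\|_p\simeq\E\|A(X',X'')\|+\sup_{x\in Z_p^{\{1\}}}\E\|A(x,X'')\|\\
 +\sup_{y\in Z_p^{\{2\}}}\E\|A(X',y)\|+\sup_{\|f\|\le1}\|f(A(X',X''))\|_p .
\end{multline*}
The vectors may be uniform on any two centered convex bodies. The sets
$Z_p^{\{j\}}$ are then their usual $L_p$-centroid bodies.
\end{example}

\section{Independent coordinates}

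In this section $E_j=\R^n$ and we compute the sets $Z_p^J$. We replace
Assumption \ref{A1} by the following one.

\begin{assumption}\label{A2}
The variables $X_i^{(j)}$, $i\in[n]$, $j\in[d]$, are independent and symmetric.
The functions $N_i^j(t)=-\log\Prob(|X_i^{(j)}|\ge t)$, $t\ge0$, are convex, and
they are normalized by $\inf\{t\,|\,N_i^j(t)\ge1\}=1$.
\end{assumption}

\noindent
Convexity gives $N_i^j(t)\le t$ for $t<1$ and $N_i^j(t)\ge t$ for $t>1$. Hence the
absolute moments of each fixed order lie between two positive constants. Put
\[
 \hat N_i^j(t)=t^2\quad(|t|\le1),\qquad \hat N_i^j(t)=N_i^j(|t|)\quad(|t|>1).
\]
These variables need not have densities, so we first compare them with
log-concave ones.

\begin{lemma}\label{order}
Let $\xi$ be symmetric with $N(t)=-\log\Prob(|\xi|\ge t)$ convex, and let
$m=\E|\xi|>0$. Let $\tilde\xi$ have the log-concave density $e^{-N(|t|)}/2m$. Then
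$\E\phi(\tilde\xi)\le\E\phi(\xi)\le\E\phi(3\tilde\xi)$ for every convex $\phi$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $\phi(x)=(|x|-t)_+$ with $t\ge0$. Since
$N(t+s)\ge N(t)+N(s)$,
\[
 m\,\Prob(|\tilde\xi|>t)=\E(|\xi|-t)_+=\int_0^\infty e^{-N(t+s)}\,ds\le m\,e^{-N(t)}.
\]
This proves the first inequality. For $t\ge m/2$ we have
\[
 \E(3|\tilde\xi|-t)_+\ge2t\,\Prob(|\tilde\xi|>t)\ge\E(|\xi|-t)_+ .
\]
For $t<m/2$ we use $\E|\tilde\xi|=\E\xi^2/2m\ge m/2$, which gives
$\E(3|\tilde\xi|-t)_+\ge m\ge\E(|\xi|-t)_+$.
\end{proof}

Replace the coordinates one at a time. By the lemma, every moment of every
multilinear form changes by a factor of at most $3^d$. By Lemma \ref{bodies}(a) so
do the sets $Z_p^J$. Thus Lemma \ref{growth}, with a larger $C$, and
Theorem \ref{main} remain valid under Assumption \ref{A2}.

\begin{definition}
Let $s\in I\subset[d]$. For $x\in E_I$ let $x_i$ be the slice of $x$ in which the
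index in position $s$ equals $i$, and let $|x_i|$ be its Euclidean norm. Put
\[
 B_p(I,s)=\Big\{x\in E_I\ \Big|\ \sum_{i=1}^n\hat N_i^s(|x_i|)\le p\Big\}.
\]
Let $\B_p^J$ be the set of all products $x^1\otimes\dots\otimes x^k$, where
$\{I_1,\dots,I_k\}$ is a partition of $J$ and $x^l\in B_p(I_l,s_l)$ for some
$s_l\in I_l$. We put $\B_p^\emptyset=\{1\}$.
\end{definition}

\begin{theorem}\label{explicit}
Let Assumption \ref{A2} hold and let $p\ge2$. For every $d$-linear map $A$ into a
Banach space,
\begin{equation}\label{vector}
 \|A(X)\|_p\simeq\max_{J\subset[d]}\ \sup_{\Phi\in\B_p^J}\E\|D(\Phi)A(X)\| .
\end{equation}
For real valued $A$,
\begin{equation}\label{scalar}
 \|A(X)\|_p\simeq\sup_{\Phi\in\B_p^{[d]}}\langle A,\Phi\rangle .
\end{equation}
\end{theorem}

\begin{remark}
Formula (\ref{scalar}) is the one conjectured in \cite{AL12}. There the maximum
over the partitions and the choices of $s_l$ is written as a sum.
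\end{remark}

We use the case $d=1$ of (\ref{scalar}), which is the Gluskin--Kwapie\'n theorem
\cite{GK95,La96}. If $B=B_p(\{s\},s)$ and $|a|_B=\sup_{x\in B}\langle a,x\rangle$,
it states that
\begin{equation}\label{GK}
 \big\|\langle a,X^{(s)}\rangle\big\|_p\simeq|a|_B\qquad(p\ge2).
\end{equation}
The norm $|\cdot|_B$ depends only on the absolute values of the coordinates and is
increasing in them. We need one estimate for it. The proof splits the coordinates
into large and small ones, in the manner of \cite{La99,AL12}.

\begin{lemma}\label{orlicz}
Let $b$ be a random vector in $\R^n$ with all moments finite, and suppose that
$\|q(b)\|_4\le K\,\E q(b)$ for every seminorm $q$, where $K\ge1$. Let
$w_i=\|b_i\|_2$ and $m=\sup_{x\in B}\|\langle x,b\rangle\|_p$. Then
\[
 \E|b|_B\le C_K\big(|w|_B+m\big).
\]
\end{lemma}

\begin{proof}
We discard the coordinates with $w_i=0$, and write $\hat N_i=\hat N_i^s$. Put
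$\lambda=|w|_B/p$ and $u_i=\min(w_i/\lambda,1)$. Then
\begin{equation}\label{usum}
 r:=\sum_iu_i^2\le p .
\end{equation}
Otherwise $\sqrt{p/r}\,u$ would belong to $B$, and testing with it would give
$|w|_B\ge\lambda\sqrt{pr}>\lambda p$.

Let $\mathcal K$ be the random set of those $i$ with $w_i>\lambda$ or
$|b_i|>\lambda$. For $i\notin\mathcal K$ we have
$|x_ib_i|\le\lambda\hat N_i(x_i)+b_i^2/\lambda$. This is clear for $|x_i|\le1$,
and for $|x_i|>1$ it follows from $\hat N_i(x_i)\ge|x_i|$. Hence
\begin{equation}\label{smallpart}
 \E\sup_{x\in B}\sum_{i\notin\mathcal K}x_ib_i
 \le\lambda p+\frac1\lambda\sum_{i:\,w_i\le\lambda}w_i^2\le2|w|_B .
\end{equation}

For $S\subset[n]$ put $\ell(S)=\sum_{i\in S}(1+\log u_i^{-2})$. We have
$\Prob(i\in\mathcal K)\le K^4u_i^4$, trivially if $u_i=1$ and by Markov's
inequality otherwise. Also $u^2(1+\log u^{-2})\le1$ for $0<u\le1$. So
$\E\,\ell(\mathcal K)\le K^4p$ by (\ref{usum}). Let $t=4K^6$ and
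$\mathcal F=\{S\,|\,\ell(S)\le tp\}$. Then
$\Prob(\mathcal K\notin\mathcal F)\le1/4K^2$, and the Cauchy--Schwarz inequality
gives
\begin{equation}\label{badpart}
 \E\,|b|_B\,1_{\{\mathcal K\notin\mathcal F\}}\le\tfrac12\,\E|b|_B .
\end{equation}

Every $S\in\mathcal F$ has $|S|\le tp$ and $\prod_{i\in S}u_i^2\ge e^{-tp}$. Since
\[
 \sum_{S\subset[n]}\prod_{i\in S}u_i^2=\prod_i(1+u_i^2)\le e^p,
\]
the family $\mathcal F$ has at most $e^{(t+1)p}$ members. For each $S\in\mathcal F$
intersect the closed convex hull of $B$ with $\R^S$. Choose a $1/2$-net of this
body, in its own norm, with at most $5^{|S|}$ points. The union $\mathcal N$ of
these nets has at most $e^{(3t+1)p}$ points, and each $x\in\mathcal N$ satisfies
$\|\langle x,b\rangle\|_p\le m$. Therefore
\[
 \E\,1_{\{\mathcal K\in\mathcal F\}}\sup_{x\in B}\sum_{i\in\mathcal K}x_ib_i
 \le2\,\E\max_{x\in\mathcal N}|\langle x,b\rangle|
 \le2|\mathcal N|^{1/p}m\le2e^{3t+1}m .
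\]
Adding (\ref{smallpart}) and (\ref{badpart}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
By Lemma \ref{bodies}(a), formula (\ref{scalar}) in the orders up to $d$ says that
for nonempty $J\subset[d]$ each of the sets $Z_p^J$ and
$\overline{\operatorname{conv}}\,\B_p^J$ lies in a bounded multiple of the other.
The function $\Phi\mapsto\E\|D(\Phi)A(X)\|$ is a seminorm. So Theorem \ref{main}
then gives (\ref{vector}) in order $d$. It remains to prove (\ref{scalar}).

We begin with an observation. Let $T$ be a real form on $E_I$, let $s\in I$ and
$B=B_p(\{s\},s)$. Write $\langle T,X^I\rangle=\sum_ib_iX_i^{(s)}$, where
$b_i=\langle T_i,X^{I\setminus\{s\}}\rangle$. By orthogonality and
Lemma \ref{growth}, $\E|b_i|\simeq\|b_i\|_2\simeq|T_i|$. Consequently
\begin{equation}\label{slices}
 \big|(\E|b_i|)_i\big|_B\simeq\big|(\|b_i\|_2)_i\big|_B\simeq\big|(|T_i|)_i\big|_B
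 =\sup_{z\in B_p(I,s)}\langle T,z\rangle .
\end{equation}

\smallskip
{\it Lower bound.} This is known from \cite{AL12}; here is the short argument. By
(\ref{GK}) and Jensen's inequality,
\[
 \|\langle T,X^I\rangle\|_p\gtrsim\E|b|_B\ge\big|(\E|b_i|)_i\big|_B .
\]
With (\ref{slices}) this shows that $B_p(I,s)$ lies in a bounded multiple of
$Z_p^I$. By Lemma \ref{bodies}(b), $\B_p^{[d]}$ lies in a bounded multiple of
$Z_p^{[d]}$.

\smallskip
{\it Upper bound.} We use induction on $d$, starting from (\ref{GK}). Let $d\ge2$
and $B=B_p(\{1\},1)$. Applying (\ref{GK}) in the first variable gives
\[
 \|A(X)\|_p\lesssim\big\|\,|A(\,\cdot\,,X^{(2)},\dots,X^{(d)})|_B\,\big\|_p .
\]
The right side is the $p$-th moment of a $(d-1)$-linear map into
$(\R^n,|\cdot|_B)$. By the induction hypothesis, (\ref{vector}) applies to it. So
it suffices to bound $\E|b|_B$, where
\[
 b_i=\big\langle A,\ e_i\otimes y\otimes X^{J'}\big\rangle,\qquad y\in\B_p^J,
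\]
and $J,J'$ are disjoint with union $\{2,\dots,d\}$. Each tensor factor is placed
in its own positions.

By Lemma \ref{growth}, the vector $b$ satisfies the hypothesis of
Lemma \ref{orlicz} with $K=K(d)$. By (\ref{slices}), the first term in that lemma
is comparable to
\[
 \sup\big\{\langle A,z\otimes y\rangle\ \big|\ z\in B_p(\{1\}\cup J',1)\big\}.
\]
By (\ref{scalar}) in order $|J'|<d$, or trivially if $J'$ is empty, the second
term is comparable to
\[
 \sup\big\{\langle A,x\otimes y\otimes z\rangle\ \big|\ x\in B,\ z\in\B_p^{J'}\big\}.
\]
All tensors in these two suprema belong to $\B_p^{[d]}$. This completes the
induction.
\end{proof}

\begin{example}[Gaussian chaos]\label{gauss}
Here $\hat N(t)\simeq t^2$, so $B_p(I,s)$ is comparable to the Euclidean ball of
radius $\sqrt p$. For standard Gaussian vectors and any Banach space we obtain
\[
 \|A(X)\|_p\simeq\max_{J\subset[d]}\ \max_{\{I_1,\dots,I_k\}}\ p^{k/2}
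 \sup_{x^l\in E_{I_l},\ |x^l|\le1}
 \E\big\|D(x^1\otimes\dots\otimes x^k)A(X)\big\| ,
\]
where the second maximum runs over the partitions of $J$. This is the conjecture
of \cite{ALM20,ALM21}. Its form for Hermite polynomials of a single Gaussian
vector follows from Proposition \ref{decouple} below.
\end{example}

\begin{example}[Rademacher chaos]
For random signs, $\hat N(t)=\infty$ when $|t|>1$. Hence
\[
 B_p(I,s)=\big\{x\in E_I\ \big|\ |x|^2\le p,\ \ |x_i|\le1\ \text{for all }i\big\}.
\]
With these sets, (\ref{scalar}) gives the moments of a real Rademacher chaos of
any order, and (\ref{vector}) gives those of a vector valued one.
\end{example}

\section{Arbitrary polynomials}

We now consider one random vector $X=(X_1,\dots,X_n)$, with independent copies
$X^{(1)},X^{(2)},\dots$, and an $F$-valued polynomial $\varphi$ of degree at most
$d$. We will see that its moments are determined by its Appell kernels
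$A_k=\E\nabla^k\varphi(X)$.

\begin{assumption}\label{A3}
The coordinates $X_i$ are independent and symmetric, have log-concave densities,
and are normalized as in Assumption \ref{A2}.
\end{assumption}

Such variables have log-concave tails. Let $P_{i,m}$ be the Appell polynomial of
degree $m$ of $X_i$. It is monic, its coefficients are bounded in terms of $m$,
and $\E P_{i,m}(X_i)=0$ for $m\ge1$. Let $\xi_{i,m}$ be a product of $m$
independent copies of $X_i$, these products being independent for different $i$.
Let $\eps_i$ be independent random signs. We use the symmetrization inequality and
the contraction principle in their standard forms
\cite[Lemma 6.3, Theorem 4.4]{LT91}. Comparing powers with products of independent
copies is a device taken from \cite{AW15}.

\begin{lemma}\label{linear}
Under Assumption \ref{A3}, for all vectors $b_{i,m}$ of a Banach space and all
$p\ge1$,
\[
 \Big\|\sum_{i=1}^n\sum_{m=1}^db_{i,m}P_{i,m}(X_i)\Big\|_p
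 \simeq\max_{1\le m\le d}\Big\|\sum_{i=1}^nb_{i,m}\xi_{i,m}\Big\|_p .
\]
\end{lemma}

\begin{proof}
The modulus of a product of $m$ numbers is at most the mean of their $m$-th
absolute powers. In the other direction, convexity of the tail function $N_i$
gives
\[
 \Prob\big(|\xi_{i,m}|\ge(t/m)^m\big)\ge e^{-mN_i(t/m)}\ge\Prob(|X_i|\ge t).
\]
So the contraction principle yields, for any vectors $b_i$,
\begin{equation}\label{powers}
 \Big\|\sum_ib_i\xi_{i,m}\Big\|_p\simeq\Big\|\sum_i\eps_ib_i|X_i|^m\Big\|_p .
\end{equation}
We have $|P_{i,m}(x)|\lesssim1+|x|^m$ and $\E|X_i|^m\simeq1$. Symmetrization,
contraction and Jensen's inequality therefore bound $\|\sum_ib_iP_{i,m}(X_i)\|_p$
by a multiple of the right side of (\ref{powers}). This proves the upper bound.

For the lower bound put $g_i=\sum_mb_{i,m}P_{i,m}$ and $M=\|\sum_ig_i(X_i)\|_p$.
Since the $g_i(X_i)$ are centered, $\|\sum_i\eps_ig_i(X_i)\|_p\le2M$. The density
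of $X_i$ is even and decreases on $\R_+$. Hence for $\frac12\le\lambda\le1$ the law
of $\lambda X_i$ is at most twice the law of $X_i$. So we may realize $X_i$ as a
variable which, according to an independent fair coin $\delta_i\in\{0,1\}$, equals
$\lambda X_i'$ when $\delta_i=1$, where $X_i'$ is a copy of $X_i$. Contraction and
Jensen's inequality give
\[
 \Big\|\sum_i\eps_ig_i(\lambda X_i')\Big\|_p
 \le2\Big\|\sum_i\eps_i\delta_ig_i(\lambda X_i')\Big\|_p
 \le2\Big\|\sum_i\eps_ig_i(X_i)\Big\|_p\le4M .
\]
The sum on the left is a polynomial in $\lambda$ of degree at most $d$. Its
coefficient of $\lambda^d$ is $\sum_i\eps_ib_{i,d}(X_i')^d$, and by Lagrange
interpolation this has norm $\lesssim M$. By (\ref{powers}) the term $m=d$ of the
maximum is $\lesssim M$. Using the upper bound, we subtract the terms $m=d$ from
the $g_i$ and continue with $m=d-1$, and so on.
\end{proof}

We also need the decoupling theorem for $U$-statistics \cite[Theorem 3.1.1]{dPG99}.
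Let $h_{\mathbf i}(x_1,\dots,x_r)$ be Banach space valued kernels, indexed by
$r$-tuples $\mathbf i$ of distinct indices. Suppose that they are invariant under
simultaneous permutations of indices and arguments. Then for $p\ge1$, with
constants depending only on $r$,
\begin{equation}\label{ustat}
 \Big\|\sum_{\mathbf i}h_{\mathbf i}(X_{i_1},\dots,X_{i_r})\Big\|_p\simeq
 \Big\|\sum_{\mathbf i}h_{\mathbf i}(X^{(1)}_{i_1},\dots,X^{(r)}_{i_r})\Big\|_p .
\end{equation}

\begin{proposition}\label{decouple}
Under Assumption \ref{A3}, for all $p\ge1$,
\[
 \|\varphi(X)\|_p\simeq\max_{0\le k\le d}\big\|A_k(X^{(1)},\dots,X^{(k)})\big\|_p .
\]
\end{proposition}

\begin{proof}
For distinct indices $\mathbf i=(i_1,\dots,i_r)$ and positive integers
$\mathbf m=(m_1,\dots,m_r)$ put
$a_{\mathbf i,\mathbf m}=\E\,\partial_{i_1}^{m_1}\cdots\partial_{i_r}^{m_r}\varphi(X)$.
Let
\[
 S_{\mathbf m}=\sum_{\mathbf i}a_{\mathbf i,\mathbf m}\prod_{l=1}^r\xi^{(l)}_{i_l,m_l},
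\]
where the $\xi^{(l)}$ are independent copies of $\xi$. For $r=0$ this is
$\E\varphi(X)$. We show that both sides are comparable to
$\max_{\mathbf m}\|S_{\mathbf m}\|_p$.

The expansion (\ref{Pexp}) reads $\varphi(X)=\sum_{r=0}^dU_r$ with
\[
 U_r=\frac1{r!}\sum_{\mathbf i}\sum_{\mathbf m}a_{\mathbf i,\mathbf m}
 \prod_{l=1}^r\frac{P_{i_l,m_l}(X_{i_l})}{m_l!}.
\]
Resample each coordinate independently with probability $1-t$ and take the
conditional expectation given $X$. This is a contraction of $L^p$ which multiplies
$U_r$ by $t^r$. By interpolation in $t\in[0,1]$ we get
$\|\varphi(X)\|_p\simeq\max_r\|U_r\|_p$. Now decouple $U_r$ by (\ref{ustat}), and
apply Lemma \ref{linear} to each of the $r$ copies in turn. The Banach space in
that lemma is the $F$-valued $L^p$ space of the other copies. The result is
$\|\varphi(X)\|_p\simeq\max_{\mathbf m}\|S_{\mathbf m}\|_p$.

Next, $A_k(X^{(1)},\dots,X^{(k)})$ is a sum over $(i_1,\dots,i_k)\in[n]^k$. We
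split it according to the partition of $[k]$ into the level sets of
$j\mapsto i_j$. The part which belongs to $\{I_1,\dots,I_r\}$ has the law of
$S_{\mathbf m}$ with $m_l=|I_l|$. It remains to bound each part by the whole sum.

For $\alpha\ne\beta$, multiply $X_i^{(\alpha)}$ and $X_i^{(\beta)}$ by the same
sign $\eps_i$, for every $i$. This preserves the joint law, and averaging over the
signs keeps exactly the terms with $i_\alpha=i_\beta$. Thus, in any $k$-linear
form, keeping these terms does not increase the $L^p$ norm, and deleting them at
most doubles it. Each part is obtained by $\binom k2$ such operations.
\end{proof}

In the final theorem the sets $\B_p^{[k]}$ are formed from $k$ copies of $X$.

\begin{theorem}\label{poly}
Let Assumption \ref{A3} hold and let $p\ge2$. For every polynomial $\varphi$ of
degree at most $d$ with values in a Banach space,
\[
 \|\varphi(X)\|_p\simeq\max_{0\le k\le d}\ \sup_{\Phi\in\B_p^{[k]}}
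 \E\,\|D(\Phi)\varphi(X)\| .
\]
For real valued $\varphi$,
\[
 \|\varphi(X)-\E\varphi(X)\|_p\simeq\max_{1\le k\le d}\ \sup_{\Phi\in\B_p^{[k]}}
 \big\langle\E\nabla^k\varphi(X),\Phi\big\rangle .
\]
\end{theorem}

\begin{proof}
The kernels $A_j$ are symmetric. So Proposition \ref{decouple} and (\ref{vector})
give
\[
 \|\varphi(X)\|_p\simeq\max_{0\le k\le j\le d}\ \sup_{\Phi\in\B_p^{[k]}}
 \E\big\|A_j(\Phi,X^{(k+1)},\dots,X^{(j)})\big\| .
\]
The Appell kernels of $D(\Phi)\varphi$ are the forms $A_j(\Phi,\cdot)$, $j\ge k$.
By Proposition \ref{decouple} with $p=1$, the maximum over $j$ is comparable to
$\E\|D(\Phi)\varphi(X)\|$. This proves the first formula. The second follows from
Proposition \ref{decouple} and (\ref{scalar}), applied to $\varphi-\E\varphi(X)$.
\end{proof}

\begin{note}
If $\varphi$ is affine in each coordinate, only $P_{i,1}(x)=x$ occurs and
Lemma \ref{linear} is not needed. Proposition \ref{decouple} and
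Theorem \ref{poly} then hold for all independent symmetric coordinates with
log-concave tails, normalized as in Assumption \ref{A2}. In particular they hold
for random signs, and hence for every function of degree at most $d$ on the
discrete cube.
\end{note}

\begin{remark}
Our results do not cover polynomials which are nonlinear in a single log-concave
vector with dependent coordinates. The lower bound in
Proposition \ref{decouple} fails there. For $X$ isotropic and uniform on a
Euclidean ball, $|X|^2$ has bounded variance, while
$\langle X^{(1)},X^{(2)}\rangle$ has variance $n$. We do not know whether the
upper bound holds for all symmetric log-concave vectors.
\end{remark}

\end{document}
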